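\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}^2}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width
0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}

\title[Rectifiable minimisers for non-convex Coulomb energies]
{Rectifiable minimisers\\ for non-convex anisotropic Coulomb energies in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

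\begin{document}

\begin{abstract}
We study the interaction energy in $\R^3$ with kernel $|x|^{-1}+\alpha x_1^2|x|^{-3}$ and quadratic confinement. For $-1<\alpha\le1$ the energy is convex, and its minimiser is known to fill a solid ellipsoid. We prove that for every $\alpha>1$ every minimiser is two-dimensional. It has a density with respect to area on a countable union of Lipschitz surfaces, and the Fourier transform of the kernel is negative at the normals to these surfaces. The dimension therefore jumps from three to two exactly when convexity is lost, and the total area of the surfaces tends to infinity as $\alpha$ decreases to $1$. For $1<\alpha<2$ the rectifiability holds for every smooth confinement.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the probability measures on $\R^3$ that minimise
\begin{equation}\label{energy}
I_\alpha(\mu):=\int_{\R^3}(W_\alpha*\mu)\,d\mu+\int_{\R^3}V\,d\mu,
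\qquad
W_\alpha(x):=\frac1{|x|}+\alpha\frac{x_1^2}{|x|^3},
\end{equation}
where $\alpha>-1$, $W_\alpha(0):=+\infty$, and the model confinement is $V(x)=|x|^2$. Up to a positive constant, the Fourier transform of the kernel is
$$
\widehat{W_\alpha}(\xi)=\frac{(1+\alpha)|\xi|^2-2\alpha\xi_1^2}{|\xi|^4}.
$$
If $\alpha\le1$ it is nonnegative, so $I_\alpha$ is convex. For $V=|x|^2$ the minimiser is then the uniform measure on a solid ellipsoid, even at the endpoint $\alpha=1$, see \cite{CMMRSV2}. If $\alpha>1$ the transform is negative on a cone around the $x_1$-axis, and the Euler-Lagrange conditions are no longer known to identify the minimisers.

Our \emph{main result}, Theorem~\ref{main}, says that for every $\alpha>1$ every minimiser has the form
\begin{equation}\label{form}
\mu=\vartheta\,\HH\mres S,
\end{equation}
where $S$ is a countably $2$-rectifiable set whose normal $n$ satisfies $\widehat{W_\alpha}(n)<0$ almost everywhere. For $1<\alpha<2$ the same holds for an arbitrary smooth confinement.

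This determines the dimension of the minimisers for the whole family \eqref{energy}. It is three when the Fourier transform is nonnegative, and two otherwise. When the cone of negative directions is very narrow one might expect a thickened surface, or a fractal of dimension slightly less than three. Neither occurs. Theorem~\ref{second} describes the two ends of the non-convex range. For $\alpha\ge\frac32$ the set $S$ is a single flat disc. As $\alpha\downarrow1$ the surfaces become orthogonal to the $x_1$-axis, their area tends to infinity, and in the limit they fill the ellipsoid.

The motivation comes from edge dislocations. The planar analogue of $W_1$ describes their interaction, and the concentration of minimisers on hypersurfaces models the formation of walls. To our knowledge, such concentration has so far been proved for anisotropic Coulomb energies only by exhibiting the minimiser. No formula is available for $\alpha$ slightly larger than $1$, and we obtain \eqref{form} from a regularity theory instead.

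\subsection{Literature review}
For the kernel $-\log|x|+\alpha x_1^2/|x|^2$ in the plane, Mora, Rondi and Scardia \cite{MRS} proved that the minimiser for $\alpha=1$ is a semi-circle law on a segment. By \cite{CMMRSV1}, it is uniform on an ellipse for $|\alpha|<1$. Since the ellipse collapses exactly at the convexity threshold, a comparison of energies settles all $\alpha>1$. This argument breaks down in $\R^3$, because the ellipsoid has not collapsed at $\alpha=1$, and the range $\alpha>1$ was left open in \cite{CMMRSV2}.

Much is now known about general kernels with nonnegative Fourier transform. Carrillo and Shu \cite{CS2,CS3} treated planar kernels and axisymmetric kernels in $\R^3$. Mateu, Mora, Rondi, Scardia and Verdera \cite{MMRSV}, whose work is our starting point, removed the symmetry assumption in the Coulomb case. They showed that the minimiser is uniform on an ellipsoid or is a semi-ellipsoid law on a flat ellipse, and they singled out the dimension of minimisers as a central difficulty. See \cite{FMMRSV} for Riesz kernels and \cite{Mora} for a survey. For general confinements, Bullion-Gauthier and Xiao \cite{BX} proved that the minimiser has an $L^2$ density if the transform is strictly positive, which for \eqref{energy} means $|\alpha|<1$.

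The closest earlier results in the non-convex regime are those of Carrillo and Shu. In \cite{CS3} they proved that the minimiser of \eqref{energy} is supported on a disc when $\alpha$ is sufficiently large, and they posed the intermediate range as an open problem. For sign-changing transforms they showed that superlevel sets of minimisers have empty interior \cite{CS1,CS2,CS3}, a property that does not exclude absolute continuity. In the plane they also related the stability of a straight piece of the support to the sign of the transform at its normal, and they observed fragmented walls numerically \cite{CS2}. Lower bounds on the dimension for radial kernels go back to \cite{BCLR}.

\subsection{Idea of the proof of the main result}
Let $\Delta u=\mu$ and $f=\partial_1u$, and let $U\ge0$ be the total potential, normalised to vanish on $\supp\mu$. The special form of $W_\alpha$ gives the local equation
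$$
\Delta U=c\,\partial_1f-\mu+\Delta V,\qquad c=\frac{2\alpha}{1+\alpha}.
$$
We show that $\limsup_{r\to0}r^{-2}\mu(B_r(x))$ is finite and positive $\mu$-almost everywhere. Each bound comes from its own nonlinear identity.

For the upper bound we multiply the equation by $|f-k|^q$, with $q$ slightly larger than $2$. This produces a divergence, the \emph{entropy production}, which is nonnegative outside $\supp\mu$ and, for $\alpha<2$, positive on flat walls. On a rough support it has no evident sign. We therefore approximate $\mu$ by minimisers of energies in which $cf$ is replaced by a bounded function of $f$. For these, a blow-up argument reduces the question to flat walls. The use of entropies together with blow-ups is borrowed from the theory of conservation laws, see for instance \cite{DLO}.

For the lower bound we use that $U$ is nonnegative and that $U-V$ is biharmonic outside $\supp\mu$. We apply an identity familiar from the thin-film equation \cite{BBD,DGG}, and estimate the flux through the support in the spirit of \cite{CET}. Where the two-dimensional density vanishes there is no flux, and suitable blow-ups of $U$ belong to $H^2$. This contradicts minimality, because one could then smooth the measure at negligible cost and gain energy by inserting oscillations.

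The same identity shows that blow-ups of $U$ are piecewise affine, and rectifiability follows.

\subsection{Plan of the paper}
Section~\ref{sec:prelim} contains the Euler-Lagrange conditions, a first growth estimate, and a compactness lemma. The main theorems are stated and proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

Unless otherwise stated, $1<\alpha\le\bar\alpha$ for a fixed $\bar\alpha<2$, and $V\in C^4(\R^3)$ tends to $+\infty$ at infinity. We set
$$
c:=\frac{2\alpha}{1+\alpha},\qquad \bar c:=\frac{2\bar\alpha}{1+\bar\alpha}<\frac43,\qquad p:=\frac72,\qquad N(x):=-\frac1{4\pi|x|}.
$$
Balls are open, and $B_r:=B_r(0)$.

\subsection{The Euler-Lagrange conditions}
We divide the energy by $4\pi(1+\alpha)$ and replace $V$ by a constant multiple, so that it becomes
$$
I(\mu)=\E(\mu)+2\int V\,d\mu,\qquad \E(\nu):=\int (W*\nu)\,d\nu,\qquad W:=\frac{W_\alpha}{4\pi(1+\alpha)}.
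$$
Since $W_\alpha=(1+\alpha)|x|^{-1}-\alpha\,\partial_1^2|x|$, convolution with $W$ is the Fourier multiplier $(|\xi|^2-c\xi_1^2)/|\xi|^4$. Hence
\begin{equation}\label{Elocal}
\E(\nu)=\int_{\R^3}\big(|\nabla N*\nu|^2-c\,(\partial_1N*\nu)^2\big)\,dx
\end{equation}
for compactly supported signed measures $\nu$ such that $|\nu|$ has finite Coulomb energy. Take $\nu=\Delta(\eta\cos(\lambda x_1))$, with $\eta$ a cut-off function and $\lambda$ large. Since $c>1$, we obtain after normalisation a function
\begin{equation}\label{Phi}
\Phi\in C_c^\infty((0,1)^3),\qquad |\Phi|\le1,\qquad \int\Phi\,dx=0,\qquad \E(\Phi)<0 .
\end{equation}

The following facts are standard and do not use convexity, see \cite{BCLR,CMMRSV2,MRS}. Minimisers exist, and each minimiser $\mu$ has finite energy and compact support $K$. With $C_\mu:=\E(\mu)+\int V\,d\mu$, the function $U:=W*\mu+V-C_\mu$ satisfies
\begin{equation}\label{EL}
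U\ge0\ \text{ a.e. in }\R^3,\qquad U\le0\ \text{ on }K,\qquad U=0\ \ \mu\text{-a.e.}
\end{equation}
Expanding $I(\mu+g\mu+\beta)\ge I(\mu)$, we also find that
\begin{equation}\label{minimal}
\E(g\mu+\beta)+2\int U\beta\,dx\ge0
\end{equation}
whenever $g\ge-1$ is bounded and Borel, $0\le\beta\in C_c(\R^3)$, and $\int g\,d\mu+\int\beta\,dx=0$. We write $u:=N*\mu$.

\subsection{Densities}
Given a finite measure $\mu$ and a constant $A>0$, we set
$$
\theta_r(x):=\frac{\mu(B_r(x))}{r^2},\qquad \theta^*(x):=\limsup_{r\to0}\theta_r(x),\qquad
t_r(x):=Ar+\sum_{j\ge0}2^{-j}\theta_{2^jr}(x).
$$
Then $t_r(y)\le Ct_r(x)$ for $|x-y|\le2r$, and
\begin{equation}\label{tail}
t_r(x)=\theta_r(x)+\tfrac12t_{2r}(x),\qquad \int_{|y-x|\ge r}\frac{d\mu(y)}{|x-y|^3}\le \frac{Ct_r(x)}r .
\end{equation}
For a minimiser we choose $A$ to bound the derivatives of $V$ of orders $2$, $3$ and $4$ within distance $20$ of $K$.

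The \emph{rescaling} with centre $x$, radius $r$ and amplitude $\lambda$ replaces
$$
\mu\ \text{ by }\ \frac{\mu(x+r\,\cdot)}{\lambda r^2},\qquad (u,U,V)\ \text{ by }\ \frac{(u,U,V)(x+r\,\cdot)}{\lambda r},\qquad A\ \text{ by }\ \frac{Ar}\lambda .
$$
It preserves \eqref{EL} and \eqref{minimal}, and it divides $\theta$ and $t$ by $\lambda$ at corresponding points and radii.

\begin{lemma}\label{lem:average}
Let $m>1$ and assume that $\int(\sup_r\theta_r)^{m-1}d\mu<\infty$. If $\eta\ge0$ is bounded, upper semicontinuous and compactly supported, then
$$
\limsup_{h\to0}\frac1h\int\eta\,t_h^m\,dx\le C_m\int\eta\,(\theta^*)^{m-1}\,d\mu .
$$
\end{lemma}

\begin{proof}
By H\"older's inequality, $t_h^m\le C(Ah)^m+C\sum_j2^{-j(m+1)/2}\theta_{2^jh}^m$. Moreover $\theta_R(x)\le4\theta_{2R}(y)$ for $y\in B_R(x)$. Writing one factor $\theta_R(x)$ as an integral over $y$ and using Fubini's theorem, we get
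$$
\frac1h\int\eta\,t_h^m\,dx\le o(1)+C\sum_{j\ge0}2^{-j(m-1)/2}\int\Big(\sup_{B_{2^jh}(y)}\eta\Big)\,\theta_{2^{j+1}h}(y)^{m-1}\,d\mu(y).
$$
The reverse Fatou lemma gives the claim.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $\mu$ be a minimiser, $r\le1$, and $\dist(x,K)\le r$. For every ball $B_\varrho(y)$,
$$
\mu\big(B_\varrho(y)\cap B_{8r}(x)\big)\le C\,t_r(x)\,r^{1/3}\varrho^{5/3},
$$
where $C$ depends only on $\bar c$. In particular $U$ is continuous, $U\ge0$ everywhere, and $U=0$ on $K$.
\end{lemma}

\begin{proof}
After rescaling, $x=0$, $r=1$ and $t_1(0)=1$. Taking Fourier transforms shows that $Z:=(-\Delta)^{1/3}W$ is a fixed positive multiple of
$$
(\Delta-c\,\partial_1^2)|z|^{1/3}=\tfrac19|z|^{-5/3}\big(4-3c+5c\,z_1^2/|z|^2\big).
$$
Thus $Z\ge C^{-1}|z|^{-5/3}$. Let $p_s$ be the heat kernel of $(-\Delta)^{1/3}$. It is a radial probability density with $p_s(z)\le Cs|z|^{-11/3}$, see \cite{BG}. The function
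$$
\frac1s(W-p_s*W)=\frac1s\int_0^sp_{s'}*Z\,ds'
$$
is nonnegative, and it tends to $Z$ at every $z\ne0$ as $s\to0$.

Let $\sigma:=\mu\mres B_{12}$, $w:=W*\sigma$, and $y\in K\cap B_8$. By \eqref{tail}, the Hessian of $U-w$ is bounded by $C$ on $B_{10}$. By \eqref{EL}, $w(y)<\infty$ and
$$
2w(y)-w(y+z)-w(y-z)\le C|z|^2\quad\text{for a.e. }z\in B_1 .
$$
For all other $z$ the left-hand side is at most $2w(y)$. We integrate against $p_s/s$ and let $s\to0$. Fatou's lemma gives
$$
\int|y-z|^{-5/3}\,d\sigma(z)\le C+C\int|y-z|^{-1}\,d\sigma(z)<\infty .
$$
Since $\sigma(\R^3)\le C$, Young's inequality lets us absorb the last integral. Hence $\sigma(B_\varrho(y))\le C\varrho^{5/3}$. A ball that meets $K\cap B_8$ lies in a ball of twice the radius centred in this set, and the estimate follows. Since $5/3>1$, it implies that $W*\mu$ is continuous.
\end{proof}

\subsection{A local system and its blow-ups}\label{sub:local}
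Let $O\subset\R^3$ be open, $v\in L^\infty(O)$, and $\phi\in C^1(\R)$ with $0<\phi'\le\bar c$. A \emph{solution} in $O$ is a pair $u,U\in W^{1,p}_{\rm loc}(O)$ such that
\begin{equation}\label{system}
\mu:=\Delta u\ge0,\qquad U\ge0,\qquad U=0\ \text{ on }\supp\mu,\qquad \Delta U=\partial_1\phi(f)-\mu+v,
\end{equation}
where $f:=\partial_1u$. Solutions are continuous, since $p>3$. Rescaling maps solutions to solutions if $\lambda=1$ or if $\phi$ is linear, and it replaces $v$ by $rv(x+r\,\cdot)/\lambda$. We may subtract from $u$ any affine function of $(x_2,x_3)$, and any affine function at all if $\phi$ is linear.

We shall use the following observation. Let $\sigma$ be a measure on $B_8$ such that
\begin{equation}\label{frostman}
\sigma(B_\varrho(y))\le a\varrho^{5/3}\quad\text{for all }y\text{ and }\varrho .
\end{equation}
Then $\|\varrho^{-2}\sigma(B_\varrho(\cdot))\|_{L^p}^p\le Ca^p\varrho^{(4-p)/3}$. Splitting $\nabla N$ into dyadic pieces, we see that $\|N*\sigma\|_{W^{1,p}(B_4)}\le Ca$, and that for fixed $a$ these potentials form a precompact subset of $W^{1,p}(B_4)$. The same holds with $W$ in place of $N$. By Lemma~\ref{lem:growth}, a minimiser therefore gives a solution in every ball, with $\phi(s)=cs$ and $v=\Delta V$.

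\begin{lemma}\label{lem:compact}
Let $(u,U)$ be a solution in $B_4$ such that $U$ has a zero in $\overline{B_1}$. Suppose that $u=N*\sigma+w$, where $\sigma$ is a measure on $B_8$ satisfying \eqref{frostman}, $w$ is harmonic in $B_4$, and
$$
\sigma(B_8)+\|D^2w\|_{L^\infty(B_4)}+\|v\|_{L^\infty(B_4)}\le t\le a .
$$
Let $\ell$ be the first-order Taylor polynomial of $w$ at $0$, and call $b:=\partial_1\ell$ the \emph{slope}. Then
\begin{equation}\label{localest}
\|f-b\|_{L^{7/5}(B_2)}\le Ct,\qquad \|u-\ell\|_{W^{1,p}(B_2)}+\|U\|_{W^{1,p}(B_2)}\le Ca .
\end{equation}
Consider a sequence of such solutions for which $a$ and $b$ are bounded, $v$ converges uniformly, and either $\phi$ is fixed or $\phi(s)=c_ns$ with $c_n\in[1,\bar c]$. After affine functions of $(x_2,x_3)$ are subtracted from $u$, a subsequence converges strongly in $W^{1,p}(B_2)$ to a solution.
\end{lemma}

\begin{proof}
The first estimate holds because $\nabla N\in L^{7/5}_{\rm loc}$. The bound and the compactness for $u-\ell$ in $W^{1,p}(B_3)$ follow from the observation above. Set
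$$
w_1:=\partial_1N*\big((\phi(f)-\phi(b))\mathbf 1_{B_3}\big)+N*(v\mathbf 1_{B_3}).
$$
By the Calder\'on-Zygmund inequality, $\|w_1\|_{W^{1,p}(B_3)}\le Ca$. The function $w_2:=U+u-\ell-w_1$ is harmonic in $B_3$. It is bounded below by $-Ca$, and it is at most $Ca$ at a zero of $U$. Harnack's inequality gives $\|w_2\|_{C^2(B_2)}\le Ca$, which proves \eqref{localest}. Along a subsequence $u-\ell$, $w_1$ and $w_2$ converge strongly. The convergence is in particular uniform, so \eqref{system} passes to the limit.
\end{proof}

We apply the lemma in two situations. In both we rescale with centre $x$, radius $r$ and amplitude $1$, where $U$ has a zero in $\overline{B_r(x)}$, and we take for $\sigma$ the rescaling of $\mu\mres B_{8r}(x)$.

\smallskip
(i) \emph{Minimisers.} By \eqref{tail} and Lemma~\ref{lem:growth}, if $\dist(x,K)\le r\le1$ the hypotheses hold with $t=a=Ct_r(x)$.

\smallskip
(ii) \emph{Solutions with $\phi(f)$ locally bounded.} Since $\Delta(U+u)=\partial_1\phi(f)+v$, for $x\in\supp\mu$ we have
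\begin{equation}\label{meanvalue}
\begin{split}
\int_0^r\frac{\mu(B_s(x))}{4\pi s^2}\,ds&=\fint_{\partial B_r(x)}u-u(x)\le\fint_{\partial B_r(x)}(U+u)-(U+u)(x)\\
&\le r\|\phi(f)\|_{L^\infty(B_r(x))}+r^2\|v\|_{L^\infty}.
\end{split}
\end{equation}
Hence $\theta_r\le C$ locally. We define $t_r$ using the restriction of $\mu$ to a ball $B\Subset O$. We choose $A$ to bound $v$ and the Hessian of $u-N*(\mu\mres B)$ on a smaller ball, in which we work. Then $t_r\le C$. Since $\min\{\varrho^2,t\}\le t^{1/6}\varrho^{5/3}$, for small $r$ the hypotheses hold with
\begin{equation}\label{caseii}
t=Ct_r(x),\qquad a=Ct_r(x)^{1/6}.
\end{equation}
Here the constants depend on the solution.

\smallskip
Suppose that $t_r(x)$ stays bounded as $r\to0$, where $x\in K$ in case (i) and $U(x)=0$ in case (ii). Let $r_n\to0$. In case (i) we subtract the slopes, and in case (ii) we assume that they are bounded. Applying the lemma at the radii $Rr_n$ for every $R\ge1$, we obtain along a subsequence a solution in $\R^3$ with $v=0$, which we call a \emph{blow-up} at $x$. On $B_R$ it satisfies $U\le CR$, and $u$ is within $CR$ of an affine function. In particular $u$ grows at most like $R\log R$.

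\section{Main results}\label{sec:main}

A set is \emph{countably $2$-rectifiable} if, up to an $\HH$-null set, it is covered by countably many Lipschitz images of $\R^2$. In the next two statements $V$ is the confinement in \eqref{energy}.

\begin{theorem}\label{main}
Assume one of the following:
\begin{enumerate}[\textnormal{(}a\textnormal{)}]
\item $V(x)=|x|^2$ and $\alpha>1$;
\item $V\in C^4(\R^3)$ tends to $+\infty$ at infinity and $1<\alpha<2$.
\end{enumerate}
Then every minimiser of $I_\alpha$ has the form $\mu=\vartheta\,\HH\mres S$, where $S$ is countably $2$-rectifiable, $\vartheta>0$, and $\int_S\vartheta^3\,d\HH<\infty$. At $\mu$-almost every point the unit normal $n$ to $S$ satisfies
$$
n_1^2>\frac{1+\alpha}{2\alpha},\qquad\text{that is,}\qquad\widehat{W_\alpha}(n)<0 .
$$
\end{theorem}

\begin{theorem}\label{second}
Let $V(x)=|x|^2$, and for $\alpha>1$ let $\mu_\alpha=\vartheta_\alpha\HH\mres S_\alpha$ be a minimiser.
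\begin{enumerate}[\textnormal{(}a\textnormal{)}]
\item For $\alpha\ge\frac32$ the minimiser is unique and independent of $\alpha$. It is a semi-ellipsoid law on a disc in $\{x_1=0\}$.
\item As $\alpha\downarrow1$, $\mu_\alpha$ converges narrowly to the uniform measure on a solid ellipsoid, and $\HH(S_\alpha)\to\infty$.
\end{enumerate}
\end{theorem}

Section~\ref{sub:entropy} establishes the entropy inequality. In Sections~\ref{sub:upper} and~\ref{sub:lower} we show that $0<\theta^*<\infty$ $\mu$-a.e., and in Section~\ref{sub:rect} we prove Theorem~\ref{main}(b). The statements specific to the quadratic confinement are proved in Section~\ref{sub:quadratic}.

\subsection{The entropy inequality}\label{sub:entropy}
The mean of $s^2$ over an interval is at least a quarter of its maximum there, and $1-1/\bar c<1/4$. By homogeneity and continuity we can fix $q\in(2,\frac52)$ such that $F(s)=|s|^q$ satisfies
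\begin{equation}\label{admissible}
\fint_JF\,ds>\Big(1-\frac1{\bar c}\Big)\max_JF\quad\text{for every non-degenerate compact interval }J.
\end{equation}
An \emph{entropy} is a function of one of the forms
$$
F(s)=|s-k|^q\qquad\text{or}\qquad F(s)=qL^{q-1}\big((L^q+|s-k|^q)^{1/q}-L\big),
$$
with $k\in\R$ and $L>0$. Entropies are of class $C^2$, tend to $+\infty$ at infinity, and have $F''(s)>0$ for $s\ne k$. Those of the second form are Lipschitz and tend to $|s-k|^q$ from below as $L\to\infty$. They are increasing concave functions of $|s-k|^q$ that vanish at $s=k$, so they also satisfy \eqref{admissible}.

Let $G$ be a primitive of $F\phi'$. The \emph{entropy production} of a solution is the distribution
\begin{equation}\label{production}
P_F:=\partial_1G(f)+\Delta\big(UF(f)\big)-2\dive\big(F(f)\nabla U\big)+vF(f).
\end{equation}
Since $q+1<p$, it is well defined and passes to the limit in Lemma~\ref{lem:compact}. Under a rescaling of amplitude $1$ it transforms like $\mu$. Outside $\supp\mu$ the function $f$ is harmonic, so \eqref{system} gives
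\begin{equation}\label{outside}
P_F=U\,F''(f)\,|\nabla f|^2\ge0\qquad\text{in }O\setminus\supp\mu .
\end{equation}
The expression \eqref{production} is linear in $F$, and it equals $\mu$ for $F\equiv1$. In the setting of Lemma~\ref{lem:compact}, apply it to $F-F(b)$, with the primitive that vanishes at $b$. H\"older's inequality with exponents $7/2$ and $7/5$, together with \eqref{localest}, gives for $\chi\in C_c^\infty(B_2)$
\begin{equation}\label{taylor}
\Big|\langle P_F,\chi\rangle-F(b)\int\chi\,d\mu\Big|\le C_\chi
\begin{cases}
\operatorname{Lip}(F)\,ta&\text{if }F\text{ is Lipschitz},\\
a^2(a+|b-k|)^{q-1}&\text{if }F(s)=|s-k|^q.
\end{cases}
\end{equation}

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $(u,U)$ be a solution in a ball, with $v=0$. If $P_F\le0$ for some entropy $F$, then $\mu=0$.
\end{lemma}

\begin{proof}
\textit{Step 1: Monotonicity.} By \eqref{outside}, $f$ is locally constant on $\{U>0\}$. Hence $U$ is harmonic on this set, and so it is subharmonic in the ball. Therefore
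$$
\partial_1\phi(f)=\mu+\Delta U\ge0 .
$$
Since $\phi$ is strictly increasing, $u$ is convex in $x_1$. As $u$ is continuous, $f$ is locally bounded. We are thus in case (ii) of Section~\ref{sub:local}, with bounded slopes.

If $U\equiv0$, then $P_F=\partial_1G(f)\ge0$, so $G(f)$ does not depend on $x_1$. Since $G$ is strictly increasing, neither does $f$, and $\mu=\partial_1\phi(f)=0$. If $U>0$ everywhere, then $\mu=0$ by \eqref{system}. We show that there is no other possibility.

\smallskip
\textit{Step 2: Reduction to a flat wall.} In the remaining case, there is a ball $B'\subset\{U>0\}$, compactly contained in the domain, and a point $z\in\partial B'$ with $U(z)=0$. Let $n$ be the inner normal to $B'$ at $z$. By \eqref{localest}, $U(y)\le C|y-z|$. Poisson's formula in $B'$ and Fatou's lemma then give
$$
0<\kappa:=\frac1{2\pi}\int_{\partial B'}\frac{U(y)}{|y-z|^3}\,d\HH(y)<\infty .
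$$
By dominated convergence in the same formula, a blow-up at $z$ satisfies $U(y)=\kappa\,y\cdot n$ for $y\cdot n\ge0$.

We blow up this new solution at a point of the plane $\Pi:=n^\perp$. By Besicovitch's differentiation theorem, for $\HH$-a.e.\ choice of the point the limit measure is $\vartheta\,\HH\mres\Pi$, with a constant $\vartheta\ge0$. In the limit we still have $P_F\le0$, and $U=\kappa\,y\cdot n$ for $y\cdot n\ge0$.

Change the sign of $n$ if necessary, so that $n_1\ge0$. By Liouville's theorem, $u-\frac\vartheta2|y\cdot n|$ is affine. Hence $f$ takes constant values $f_\pm$ on $\{\pm y\cdot n>0\}$, with $f_+-f_-=\vartheta n_1$. On these half-spaces $U$ is harmonic, has linear growth and vanishes on $\Pi$. So $U=\kappa_\pm|y\cdot n|$ there, with $\kappa_\pm\ge0$, and \eqref{system} gives
$$
0<\kappa_++\kappa_-=n_1\big(\phi(f_+)-\phi(f_-)\big)-\vartheta .
$$
In particular $n_1>0$ and $f_+>f_-$.

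\smallskip
\textit{Step 3: The production of a flat wall.} Let $J:=[f_-,f_+]$ and $F_*:=\max_JF$. Since $\vartheta\ge n_1|J|$, we have $\kappa_++\kappa_-\le n_1\int_J(\phi'-1)$. By \eqref{production}, $P_F$ is the multiple of $\HH\mres\Pi$ with coefficient
\begin{align*}
n_1\int_JF\phi'-\kappa_+F(f_+)-\kappa_-F(f_-)&\ge n_1\int_J\big(F_*-\phi'\,(F_*-F)\big)\\
&\ge n_1\int_J\big(\bar cF-(\bar c-1)F_*\big).
\end{align*}
This is positive by \eqref{admissible}, which contradicts $P_F\le0$.
\end{proof}

\begin{lemma}\label{lem:bounded}
If $\phi$ is bounded and $F$ is a Lipschitz entropy, then every solution satisfies $P_F\ge0$.
\end{lemma}

\begin{proof}
The claim is local, and we are in case (ii) of Section~\ref{sub:local}. Let $\chi_h$ be a standard mollifier supported in $B_h$. If $\dist(x,\supp\mu)>h$, then $(P_F*\chi_h)(x)\ge0$ by \eqref{outside}. Otherwise \eqref{caseii}, \eqref{taylor} and $F\ge0$ give
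$$
(P_F*\chi_h)(x)\ge-Ch^{-1}t_h(x)^{7/6}.
$$
By Lemma~\ref{lem:average}, $P_F\ge-C(\theta^*)^{1/6}\mu$. Thus $P_F$ is a Radon measure. Its negative part is absolutely continuous with respect to $\mu$ and is concentrated on $\{\theta^*>0\}$.

Suppose that the negative part is not zero. By the differentiation theorem there is a point $x$ with $\theta^*(x)>0$ and $P_F^+(B_r(x))=o(\mu(B_r(x)))=o(r^2)$. Rescale at $x$ with amplitude $1$, along radii for which $\theta_{r_n}(x)\to\theta^*(x)$. Estimate \eqref{taylor}, with $\chi\ge\mathbf 1_{B_1}$, shows that $F(b_n)$ is bounded, and hence so are the slopes $b_n$. Lemma~\ref{lem:compact} now yields a solution in $B_2$ with $v=0$, $P_F\le0$ and non-zero measure. This contradicts Lemma~\ref{lem:rigid}.
\end{proof}

\begin{prop}\label{prop:entropy}
Every minimiser satisfies $P_F\ge0$ for every entropy $F$.
\end{prop}

\begin{proof}
\textit{Step 1: A truncated problem.} Let $\mu$ be a minimiser, with $K\subset B_R$. For $M>0$ set
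$$
H_M(s):=cM^2\log\cosh(s/M),\qquad \phi_M(s):=H_M'(s)=cM\tanh(s/M).
$$
Then $0<\phi_M'\le c$ and $0\le2H_M(s)\le cs^2$, and $2H_M(s)\to cs^2$ as $M\to\infty$. For probability measures $\nu$ on $\overline{B_R}$ with finite Coulomb energy, let
$$
J_M(\nu):=\int\big(|\nabla N*\nu|^2-2H_M(\partial_1N*\nu)\big)\,dx+2\int V\,d\nu+\int\Gamma*(\nu-\mu)\,d(\nu-\mu),
$$
where $\Gamma(x):=e^{-|x|^2}$. The last term is narrowly continuous, and it is positive unless $\nu=\mu$. By \eqref{Elocal}, the sum of the other terms is at least $I(\nu)$.

Since $W_\alpha\ge|x|^{-1}$, the gradients $\nabla N*\nu$ along a minimising sequence are bounded in $L^2$. A subsequence converges in $L^1_{\rm loc}$, and all are bounded by $C|x|^{-2}$ outside $B_{2R}$. As $H_M$ is Lipschitz and at most quadratic, its integral converges. Hence $J_M$ has a minimiser $\mu_M$.

Put $u_M:=N*\mu_M$, $f_M:=\partial_1u_M$ and $V_M:=V+\Gamma*(\mu_M-\mu)$. Taking first variations, we find that $\mu_M$ and
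$$
U_M:=-u_M+\partial_1N*\phi_M(f_M)+V_M-C_M
$$
satisfy \eqref{EL} in $B_R$, where
$$
C_M:=\int\big(|\nabla u_M|^2-f_M\,\phi_M(f_M)\big)\,dx+\int V_M\,d\mu_M .
$$
The function $U_M+u_M$ is continuous, because $\phi_M(f_M)\in L^2\cap L^\infty$. This and \eqref{EL} suffice for \eqref{meanvalue} to hold for a.e.\ $r$. Therefore $\mu_M(B_r(x))\le Cr^2$ locally in $B_R$, with $C$ depending on $M$, and $(u_M,U_M)$ is a solution in $B_R$ with $\phi=\phi_M$ and $v=\Delta V_M$. By Lemma~\ref{lem:bounded}, its production is nonnegative for every Lipschitz entropy.

\smallskip
\textit{Step 2: Passage to the limit.} We have
$$
I(\mu)\le I(\mu_M)\le J_M(\mu_M)\le J_M(\mu)\to I(\mu)\qquad\text{as }M\to\infty .
$$
So the last term of $J_M(\mu_M)$ tends to zero, $\mu_M\to\mu$ narrowly, and $\E(\mu_M)\to\E(\mu)$. The energies with kernels $|x|^{-1}$ and $x_1^2|x|^{-3}$ are both lower semicontinuous, so each of them converges. It follows that $\nabla u_M\to\nabla u$ and $\phi_M(f_M)\to cf$ strongly in $L^2(\R^3)$.

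Since $W*\mu=-u+c\,\partial_1N*f$, we obtain $U_M\to U$ in $H^1(B_R)$. For a Lipschitz entropy every term under a derivative in \eqref{production} has at most quadratic growth, so the inequality $P_F\ge0$ passes to the limit. Finally we let $L\to\infty$ in the definition of $F$, using $f,\nabla U\in L^p_{\rm loc}$. Since $R$ was arbitrary, the proof is complete.
\end{proof}

\subsection{The upper density bound}\label{sub:upper}

\begin{prop}\label{prop:upper}
Let $\mu$ be a minimiser, $x\in K$, and $r\le\frac14$. For every $\Lambda\ge1$,
\begin{equation}\label{weak}
\mu\Big(\Big\{y\in B_{2r}(x):\ \sup_{\varrho\le r}\theta_\varrho(y)>\Lambda\,t_r(x)\Big\}\Big)\le C\Lambda^{-q}\,t_r(x)\,r^2,
\end{equation}
where $C$ depends only on $\bar c$. In particular $\sup_\varrho\theta_\varrho\in L^2(\mu)$.
\end{prop}

\begin{proof}
Write $P_k$ for the production of $|s-k|^q$. By Proposition~\ref{prop:entropy} it is a nonnegative measure.

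\smallskip
\textit{Step 1: A concentration of mass forces production.} We claim that there is $\ep=\ep(\bar c)>0$ such that, for $y\in K$, $\varrho\le1$ and $k\in\R$,
\begin{equation}\label{force}
t_\varrho(y)\le3\theta_\varrho(y),\quad A\varrho\le\ep\,\theta_\varrho(y)\qquad\Longrightarrow\qquad P_k(B_{2\varrho}(y))\ge\ep\,\theta_\varrho(y)^{q+1}\varrho^2 .
\end{equation}
Otherwise, take a sequence of counterexamples with $\ep\to0$. Rescale each with centre $y$, radius $\varrho$ and amplitude $\theta_\varrho(y)$, and subtract a multiple of $x_1$ from $u$ so that $k=0$. We obtain solutions with $\mu_n(B_1)=1$, with $v_n\to0$, and with total production in $B_2$ tending to zero. They satisfy the hypotheses of Lemma~\ref{lem:compact} with $a\le C$. By \eqref{taylor}, $|b_n|^q\le C(1+|b_n|)^{q-1}$, so the slopes are bounded. The limit has zero production and non-zero measure, contrary to Lemma~\ref{lem:rigid}.

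\smallskip
\textit{Step 2: A covering argument.} Let $T:=t_r(x)$. We apply \eqref{taylor} at the centre $x$ and radius $4r$, with $k$ equal to the slope. This gives
\begin{equation}\label{total}
P_k(B_{4r}(x))\le CT^{q+1}r^2 .
\end{equation}
Since $\mu(B_{2r}(x))\le8Tr^2$, it is enough to prove \eqref{weak} for large $\Lambda$, with the supremum restricted to the radii $2^{-j}r$.

Let $y\in K$ belong to the set in question, and let $\varrho=2^{-j}r$ be the largest of these radii with $\theta_\varrho(y)>\Lambda T$. By \eqref{tail},
$$
t_\varrho(y)\le2\theta_\varrho(y)+t_r(y)\le2\theta_\varrho(y)+CT .
$$
Moreover $A\varrho\le T$. So \eqref{force} applies if $\Lambda$ is large, and also $\mu(B_{10\varrho}(y))\le C\theta_\varrho(y)\varrho^2$. Hence
$$
\mu(B_{10\varrho}(y))\le C(\Lambda T)^{-q}P_k(B_{2\varrho}(y)).
$$
Vitali's covering lemma and \eqref{total} give \eqref{weak}. The last assertion follows because $q>2$ and $K$ is compact.
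\end{proof}

\subsection{The lower density bound}\label{sub:lower}
We first show that the two-dimensional density is the only obstruction to an $H^2$ estimate for $U$.

\begin{lemma}\label{lem:film}
Let $\mu$ be a minimiser, or a rescaling of one, and let $\eta\in C_c^\infty(\R^3)$. For every $\ep>0$,
\begin{multline}\label{film}
\int_{\R^3\setminus K}\eta^2\Big(\frac{U\,|D^2U|^2}{U+\ep}+\frac{\ep\,|\nabla U|^4}{(U+\ep)^3}\Big)dx\\
\le C\int_{\supp\eta}\big(U^2+|\nabla U|^2+U|\Delta^2V|\big)\,dx+\frac C\ep\int_{\supp\eta}(\theta^*)^2\,d\mu,
\end{multline}
where $C$ depends only on $\eta$ and $\bar c$.
\end{lemma}

\begin{proof}
Let $\psi''(s)=s/(s+\ep)$, with $\psi(0)=\psi'(0)=0$. For $s\ge0$,
\begin{gather*}
0\le\psi\le\min\{s^2,s^3/\ep\},\qquad0\le\psi'\le s,\qquad 0\le\psi''\le\min\{1,s/\ep\},\\
0\le\psi'''\le\frac1\ep,\qquad -\psi''''=\frac{2\ep}{(s+\ep)^3}\ge2(\psi''')^2 .
\end{gather*}
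Let a subscript $\omega$ denote differentiation in the direction $\omega\in\mathbb S^2$, and evaluate $\psi$ and its derivatives at $U$. Outside $K$, the chain rule gives
\begin{equation}\label{identity}
\psi''U_{\omega\omega}^2-\tfrac13\psi''''U_\omega^4=\psi'\,U_{\omega\omega\omega\omega}-\big(\psi(U)\big)_{\omega\omega\omega\omega}+2\big(\psi''U_\omega^2\big)_{\omega\omega}-\tfrac43\big(\psi'''U_\omega^3\big)_\omega .
\end{equation}
The averages over $\omega$ satisfy
$$
\fint U_{\omega\omega}^2\ge\tfrac2{15}|D^2U|^2,\qquad\fint U_\omega^4=\tfrac15|\nabla U|^4,\qquad\fint U_{\omega\omega\omega\omega}=\tfrac15\Delta^2U=\tfrac15\Delta^2V,
$$
where we used that $W$ is biharmonic away from the origin.

Choose a smooth $\zeta_h$ with values in $[0,1]$ such that $\zeta_h=0$ where $\dist(\cdot,K)\le h/2$, $\zeta_h=1$ where $\dist(\cdot,K)\ge h$, and $|D^j\zeta_h|\le Ch^{-j}$ for $j\le4$. We multiply \eqref{identity} by $\eta^2\zeta_h$, integrate by parts in the last three terms, and average over $\omega$.

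Consider first the terms in which $\zeta_h$ is not differentiated. One of them is bounded by $C\zeta_h\psi'''|U_\omega|^3|\eta||\nabla\eta|$, which is at most
$$
-\tfrac16\eta^2\zeta_h\,\psi''''U_\omega^4+C|\nabla\eta|^2|\nabla U|^2 .
$$
We absorb the first summand on the left. All the rest is bounded by the first integral on the right of \eqref{film}.

The remaining terms are supported where $h/2\le\dist(x,K)\le h$. At such a point $x$, \eqref{localest} and \eqref{tail} give $U\le Ch\,t_h(x)$ and $|D^2U|\le Ct_h(x)/h$ on $B_{h/4}(x)$. Hence $|\nabla U(x)|\le Ct_h(x)$, and these terms are bounded by
$$
\frac C{\ep h}\int_{\supp\eta}t_h^3\,dx .
$$
We let $h\to0$ and use Lemma~\ref{lem:average} with $m=3$, which applies by Proposition~\ref{prop:upper}.
\end{proof}

The next two lemmas use the non-convexity, through the function $\Phi$ in \eqref{Phi}. The idea of testing minimality with localised oscillations is due to Carrillo and Shu \cite{CS1}. The choice of a cube of almost maximal density in the first proof is a standard device in the study of microsets, compare \cite{Fur}.

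\begin{lemma}\label{lem:scales}
If $\mu$ is a minimiser, then $\limsup_{r\to0}\theta_r(x)/t_r(x)>0$ for $\mu$-a.e.\ $x$.
\end{lemma}

\begin{proof}
If $\theta_r(x)/t_r(x)\to0$, then $t_r(x)/t_{2r}(x)\to\frac12$ by \eqref{tail}. Hence $\mu(B_r(x))=O(r^\gamma)$ for every $\gamma<3$.

Suppose that this happens on a set of positive measure, and let $2<\gamma<3$. Then some non-zero restriction $\sigma$ of $\mu$ satisfies $\sup_Q\sigma(Q)/l(Q)^\gamma<\infty$, where $Q$ ranges over the dyadic cubes and $l(Q)$ is the side length. Choose a cube for which this ratio exceeds $\gamma/3$ times the supremum. Restrict $\sigma$ to it, and rescale to a probability measure $\sigma_\gamma$ on $[0,1)^3$. Then $\sigma_\gamma(Q)\le(3/\gamma)\,l(Q)^\gamma$ for all dyadic cubes.

As $\gamma\to3$, this forces $\sigma_\gamma$ to converge to Lebesgue measure on the unit cube. It also makes $W(x-y)$ uniformly integrable with respect to $\sigma_\gamma\otimes\sigma_\gamma$. Consequently
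$$
\E\Big(\Big(\Phi-\int\Phi\,d\sigma_\gamma\Big)\sigma_\gamma\Big)\to\E(\Phi)<0 .
$$
After scaling back and multiplying by a small constant, this contradicts \eqref{minimal} with $\beta=0$.
\end{proof}

By a \emph{limit} of a minimiser at $x\in K$ we mean a solution, in $B_2$ or in $\R^3$, obtained through Lemma~\ref{lem:compact} from rescalings with radii $r_n\to0$ and amplitudes $\lambda_n\ge C^{-1}t_{r_n}(x)$, after subtracting affine functions from $u$. Blow-ups are a special case. We denote the limit measure by $\tau$.

For a limit, $v$ is constant. So, by \eqref{system}, $U-W*(\tau\mres B)$ is biharmonic in every ball $B$ compactly contained in the domain. If $\tau\ne0$, the limit also satisfies \eqref{minimal} for all $g$ and $\beta$ that are continuous and compactly supported in the domain, with $\min g>-1$. To see this, restore the mass constraint for $\mu_n$ by adding to $g$ a vanishing multiple of a fixed function. The energies then converge, because of the uniform bound \eqref{frostman}.

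\begin{lemma}\label{lem:nondeg}
If a limit of a minimiser satisfies $U\in H^2_{\rm loc}(O)$ in an open set $O$, then $\tau(O)=0$.
\end{lemma}

\begin{proof}
We may assume that $\tau\ne0$. After a translation, it suffices to show that $\tau(B_s)=0$ whenever $B_{4s}\Subset O$. Fix $L\ge10$, to be chosen below, and let $h$ be small. Divide $\R^3$ into cubes $Q$ of side $h$ and centres $x_Q$, and set
$$
\mathcal N(R):=\sum_{|x_Q|\le R}\tau(Q)^2 .
$$

\textit{Step 1: A competitor.} For $R\le3s$, let $0\le\eta\le\frac12$ equal $\frac12$ on $B_{R+h}$, be supported in $B_{R+Lh}$, and satisfy $|\nabla\eta|\le1/(Lh)$. Put $\sigma:=\eta\tau$. Let $\chi_h$ be a radial mollifier supported in $B_{3h}$, with $\chi_h\ge c_0h^{-3}$ on $B_{2h}$. Let $\Phi_Q$ be the function $\Phi$ transferred to $Q$ by a translation and a dilation. For any choice of signs,
$$
\beta:=\sigma*\chi_h+c_0h^{-3}\sum_Q\pm\,\sigma(Q)\Phi_Q
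$$
is nonnegative and has the same mass as $\sigma$. We use \eqref{minimal} with $g=-\eta$ and average over the signs. Since $\E(\Phi_Q)=h^5\E(\Phi)$, we get
\begin{equation}\label{gain}
\frac{c_0^2|\E(\Phi)|}h\sum_Q\sigma(Q)^2\le2\int U*\chi_h\,d\sigma+\iint W_h(x-y)\,\eta(x)\eta(y)\,d\tau(x)\,d\tau(y),
\end{equation}
where $W_h:=W*D_h$ and $D_h:=(\delta_0-\chi_h)*(\delta_0-\chi_h)$.

Convolution with $\delta_0-\chi_h$ maps a biharmonic function to a multiple of its Laplacian, so convolution with $D_h$ annihilates it. Therefore $W_h$ is supported in $\overline{B_{6h}}$, and $W_h*\tau=U*D_h$ on $\supp\eta$. Moreover $|W_h(z)|\le C/|z|$. The double integral in \eqref{gain} equals
$$
\int\eta^2\,(U*D_h)\,d\tau-\frac12\iint W_h(x-y)\big(\eta(x)-\eta(y)\big)^2\,d\tau(x)\,d\tau(y).
$$
We conclude that
\begin{equation}\label{iterate}
\mathcal N(R)\le Ch\sum_{|x_Q|\le R+2Lh}\tau(Q)\sup_{B_{8h}(x_Q)}U+\frac C{L^2}\,\mathcal N(R+2Lh).
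\end{equation}

\textit{Step 2: Iteration.} By Morrey's inequality, on $B_{8h}(x_Q)$ the function $U$ differs from an affine function by at most $Ch^{1/2}\|D^2U\|_{L^2(B_{8h}(x_Q))}$. If $\tau(Q)>0$, then $U$ has a zero in $\overline Q$. Since $U\ge0$, a bound of the same form then holds for $U$ itself. We insert it in \eqref{iterate}, apply Young's inequality, and fix $L$ large. This gives
$$
\mathcal N(R)\le\tfrac12\,\mathcal N(R+2Lh)+Ch^3e_h,\qquad e_h:=\int_{B_{4s}\cap\{\dist(\cdot,\{U=0\})\le9h\}}|D^2U|^2\,dx .
$$
Here $e_h\to0$, because $D^2U=0$ a.e.\ on $\{U=0\}$. Iterating from $R=2s$ to $R=3s$, we find $\mathcal N(2s)\le C2^{-s/(2Lh)}+Ch^3e_h$. By the Cauchy-Schwarz inequality, $\tau(B_s)^2\le Ch^{-3}\mathcal N(2s)\to0$.
\end{proof}

\begin{prop}\label{prop:lower}
If $\mu$ is a minimiser, then $\theta^*>0$ $\mu$-a.e.
\end{prop}

\begin{proof}
Suppose not. By Lemma~\ref{lem:scales}, there are a $\mu$-density point $x$ of $\{\theta^*=0\}$ and radii $r_n\to0$ with $t_{r_n}(x)\le C\theta_{r_n}(x)$. Rescale at $x$ with amplitudes $\theta_{r_n}(x)$, and denote the results by $\mu_n$, $U_n$, $V_n$ and $\theta_n^*$. A subsequence converges to a limit in $B_2$ with $\tau(\overline{B_1})\ge1$.

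By \eqref{weak}, for every large $\Lambda$,
$$
\int_{B_2}(\theta_n^*)^2\,d\mu_n\le\Lambda^2\mu_n\big(B_2\cap\{\theta_n^*>0\}\big)+C\Lambda^{2-q}.
$$
The first term on the right tends to zero by the choice of $x$, since $\mu_n(B_2)\le C$. As $q>2$, the left-hand side tends to zero.

Let $T$ be a smooth function with $T(s)=0$ for $s\le1$ and $T(s)=s$ for $s\ge2$, and set $T_\ep(s):=\ep T(s/\ep)$. The function $T_\ep(U_n)$ vanishes near $\supp\mu_n$, and the square of its Hessian is bounded by a constant times the expression in brackets on the left of \eqref{film}. The functions $U_n$ are bounded in $H^1(B_2)$, and $\Delta^2V_n\to0$. Hence
$$
\limsup_{n\to\infty}\|D^2T_\ep(U_n)\|_{L^2(B_{3/2})}\le C,
$$
with $C$ independent of $\ep$. Letting $n\to\infty$ and then $\ep\to0$, we obtain $U\in H^2(B_{3/2})$ in the limit. Lemma~\ref{lem:nondeg} gives $\tau(B_{3/2})=0$, a contradiction.
\end{proof}

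\subsection{Rectifiability}\label{sub:rect}
We use two classical facts. First, if $0<\theta^*<\infty$ $\mu$-a.e., then $\mu$ is concentrated on countably many Borel sets of finite $\HH$ measure, on each of which it is comparable to $\HH$ \cite[Theorem~6.9]{Mat}. Second, let $E$ be purely $2$-unrectifiable with $\HH(E)<\infty$, and let $X$ be a circular double cone of positive aperture. Then
\begin{equation}\label{cone}
\limsup_{r\to0}r^{-2}\,\HH\big(E\cap(x+X)\cap B_r(x)\big)>0\qquad\text{for }\HH\text{-a.e. }x\in E,
\end{equation}
see \cite[Corollary~15.16]{Mat}.

\begin{proof}[Proof of Theorem~\textnormal{\ref{main}(b)}]
By Propositions~\ref{prop:upper} and~\ref{prop:lower}, $0<\theta^*<\infty$ $\mu$-a.e. By \eqref{film} with $\ep=1$, the measure $U|D^2U|^2\,dx$ on $\R^3\setminus K$ is finite on bounded sets, and it is singular with respect to $\mu$. So at $\mu$-a.e.\ $x$ the quantity $t_r(x)$ stays bounded as $r\to0$, and
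\begin{equation}\label{nodiss}
\int_{B_r(x)\setminus K}U|D^2U|^2\,dy=o(r^2).
\end{equation}
Fix such a point, and consider a blow-up at $x$ with $\tau\ne0$.

\smallskip
\textit{Step 1: The measure $\tau$ lies on at most two planes.} By \eqref{nodiss}, the blow-up $U$ is affine on each component of $\{U>0\}$. Since $U$ is continuous and $U(0)=0$, each component is a half-space. There are thus at most two components, with parallel boundaries. By Lemma~\ref{lem:nondeg}, $\tau$ is concentrated on these boundary planes. In particular there is at least one.

Let $\Pi$ be such a plane, with unit normal $n$. Near $\Pi$ we have $\Delta U=\kappa\,\HH\mres\Pi$ with $\kappa>0$. By \eqref{system}, $\Delta^2U=(c\,\partial_1^2-\Delta)\tau$. We test this equation with $\frac12\dist(\cdot,\Pi)^2\eta$, where $\eta$ is supported near $\Pi$, and obtain
$$
\kappa\int_\Pi\eta\,d\HH=(cn_1^2-1)\int_\Pi\eta\,d\tau .
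$$
Therefore $cn_1^2>1$, and $\tau\mres\Pi=\vartheta\,\HH\mres\Pi$ for a constant $\vartheta>0$.

\smallskip
\textit{Step 2: There is only one plane, and it contains the origin.} We show that $\{U=0\}=\Pi$. Otherwise $U$ vanishes on a slab adjacent to $\Pi$. Choose orthonormal coordinates $(y',y_n)$ in which $\Pi=\{y_n=0\}$ and the slab is $\{0\le y_n\le d\}$. Let $\beta_0\in C_c(0,d)$ be a probability density, and let $0\le\eta\le1$ be a non-zero function in $C_c^\infty(\R^2)$. The signed measure
$$
\nu_R:=\tfrac\vartheta2\,\eta(y'/R)\,dy'\otimes\big(\beta_0\,dy_n-\delta_0\big)
$$
is admissible in \eqref{minimal}, and $U$ vanishes on its support. Hence $\E(\nu_R)\ge0$.

On the other hand, $R^{-2}\E(\nu_R)$ is a fixed positive multiple of
$$
\int_{\R^2}\int_\R|\widehat\eta(\xi')|^2\,\Big|\int(e^{-i\xi_ns}-1)\beta_0(s)\,ds\Big|^2\,\widehat{W_\alpha}\Big(\frac{\xi'}R+\xi_nn\Big)\,d\xi_n\,d\xi' .
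$$
The integrand is bounded in absolute value by $C|\widehat\eta(\xi')|^2\min\{1,\xi_n^{-2}\}$. So, as $R\to\infty$, the integral tends to a positive multiple of $1-cn_1^2<0$. This is a contradiction.

\smallskip
\textit{Step 3: Conclusion.} Every blow-up measure at $x$ is thus either zero or supported on a plane through the origin with $n_1^2>1/c>\frac34$. Such a plane meets the cone $X:=\{|y_1|\ge|y|/2\}$ only at the origin. Hence
$$
\mu\big((x+X)\cap B_r(x)\big)=o(r^2)\qquad\text{for }\mu\text{-a.e. }x .
$$
By \eqref{cone}, the sets on which $\mu$ is comparable to $\HH$ have no purely unrectifiable part of positive measure. So $\mu=\vartheta\,\HH\mres S$, with $S$ countably $2$-rectifiable and $\vartheta>0$.

At $\mu$-a.e.\ $x$ the blow-up measure is then $\vartheta(x)$ times area on the approximate tangent plane. Step~1 gives $n_1^2>1/c$ for its normal. Finally $\theta^*=\pi\vartheta$, so $\int_S\vartheta^3\,d\HH<\infty$ by Proposition~\ref{prop:upper}.
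\end{proof}

\subsection{The quadratic confinement}\label{sub:quadratic}

\begin{proof}[Proof of Theorems~\textnormal{\ref{second}(a)} and \textnormal{\ref{main}(a)}]
We use a comparison of energies, as in \cite{CMMRSV1,CS3}. Let
$$
\widetilde W(x):=\frac1{|x|}\Big(1+\frac34\frac{x_1^2}{|x|^2}+\frac34\frac{x_1^4}{|x|^4}\Big).
$$
Up to a positive factor and a permutation of the axes, this is the kernel of \cite[Example~3.4]{MMRSV}. It is proved there that the corresponding energy with quadratic confinement has a unique minimiser $\widetilde\mu$, and that $\widetilde\mu$ is a semi-ellipsoid law. In particular $\widetilde\mu$ has a bounded density with respect to area on a flat ellipse centred at the origin. By uniqueness it is invariant under rotations about the $x_1$-axis, so the ellipse is a disc in $\{x_1=0\}$.

For $\alpha\ge\frac32$ we have $W_\alpha\ge\widetilde W$, with equality on $\{x_1=0\}$. Hence $\widetilde\mu$ is the unique minimiser of $I_\alpha$. This proves Theorem~\ref{second}(a), and Theorem~\ref{main}(a) for $\alpha\ge\frac32$. The range $1<\alpha<\frac32$ is covered by Theorem~\ref{main}(b).
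\end{proof}

\begin{proof}[Proof of Theorem~\textnormal{\ref{second}(b)}]
Take $\bar\alpha=\frac32$. The constant $A$ can be chosen independently of $\alpha$, and by \eqref{EL} the supports lie in a fixed ball. By \cite{CMMRSV2}, $I_1$ has a unique minimiser $\mu_1$, which is uniform on a solid ellipsoid. Since
$$
I_1(\mu_\alpha)\le I_\alpha(\mu_\alpha)\le I_\alpha(\mu_1)\to I_1(\mu_1),
$$
lower semicontinuity gives $\mu_\alpha\to\mu_1$ narrowly.

Fix $r\le\frac14$. As $\mu_1$ has a bounded density, the quantities $t_r$ of $\mu_\alpha$ satisfy
$$
\limsup_{\alpha\downarrow1}\ \sup_xt_r(x)\le Cr\log(1/r).
$$
By \eqref{weak}, $\int_{B_{2r}(x)}\vartheta_\alpha\,d\mu_\alpha\le Ct_r(x)^2r^2$ for $x\in\supp\mu_\alpha$. We cover the support by $Cr^{-3}$ such balls and obtain
$$
\limsup_{\alpha\downarrow1}\int_{S_\alpha}\vartheta_\alpha^2\,d\HH\le Cr\log^2(1/r).
$$
Since $r$ is arbitrary, the integral tends to zero. The claim follows from the Cauchy-Schwarz inequality $1\le\HH(S_\alpha)\int_{S_\alpha}\vartheta_\alpha^2\,d\HH$.
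\end{proof}

\begin{remark}
Since the confinement in Theorem~\ref{main}(b) is arbitrary, a linear change of variables extends it to the kernels $W_\alpha(Bx)$, with $B$ an invertible matrix and $1<\alpha<2$. The proof depends on the local system \eqref{system}, and we make no claim for other anisotropies.

The theorem describes the measure $\mu$. It does not show that the surfaces are smooth, or that the closed support of $\mu$ is no larger than $S$. We also do not know whether the restriction $\alpha<2$ for general confinements can be removed. It enters through Lemma~\ref{lem:growth} and \eqref{admissible}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCLR} D.~Balagu\'e, J.A.~Carrillo, T.~Laurent, G.~Raoul, Dimensionality of local minimizers of the interaction energy, \emph{Arch. Ration. Mech. Anal.} \textbf{209} (2013), 1055--1088.

\bibitem{BBD} E.~Beretta, M.~Bertsch, R.~Dal Passo, Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation, \emph{Arch. Ration. Mech. Anal.} \textbf{129} (1995), 175--200.

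\bibitem{BG} R.M.~Blumenthal, R.K.~Getoor, Some theorems on stable processes, \emph{Trans. Amer. Math. Soc.} \textbf{95} (1960), 263--273.

\bibitem{BX} T.~Bullion-Gauthier, K.~Xiao, $L^2$-regularity of minimizers of anisotropic interaction functionals, arXiv:2609.19181.

\bibitem{CMMRSV1} J.A.~Carrillo, J.~Mateu, M.G.~Mora, L.~Rondi, L.~Scardia, J.~Verdera, The ellipse law: Kirchhoff meets dislocations, \emph{Comm. Math. Phys.} \textbf{373} (2020), 507--524.

\bibitem{CMMRSV2} J.A.~Carrillo, J.~Mateu, M.G.~Mora, L.~Rondi, L.~Scardia, J.~Verdera, The equilibrium measure for an anisotropic nonlocal energy, \emph{Calc. Var. Partial Differential Equations} \textbf{60} (2021); arXiv:1907.00417.

\bibitem{CS1} J.A.~Carrillo, R.~Shu, From radial symmetry to fractal behavior of aggregation equilibria for repulsive-attractive potentials, \emph{Calc. Var. Partial Differential Equations} \textbf{62} (2023); arXiv:2107.05079.

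\bibitem{CS2} J.A.~Carrillo, R.~Shu, Global minimizers of a large class of anisotropic attractive-repulsive interaction energies in 2D, \emph{Comm. Pure Appl. Math.} \textbf{77} (2024); arXiv:2202.09237.

\bibitem{CS3} J.A.~Carrillo, R.~Shu, Minimizers of 3D anisotropic interaction energies, \emph{Adv. Calc. Var.} \textbf{17} (2024); arXiv:2206.14054.

\bibitem{CET} P.~Constantin, W.~E, E.S.~Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} \textbf{165} (1994), 207--209.

\bibitem{DGG} R.~Dal Passo, H.~Garcke, G.~Gr\"un, On a fourth-order degenerate parabolic equation: global entropy estimates, existence, and qualitative behavior of solutions, \emph{SIAM J. Math. Anal.} \textbf{29} (1998), 321--342.

\bibitem{DLO} C.~De Lellis, F.~Otto, Structure of entropy solutions to the eikonal equation, \emph{J. Eur. Math. Soc.} \textbf{5} (2003), 107--145.

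\bibitem{FMMRSV} R.L.~Frank, J.~Mateu, M.G.~Mora, L.~Rondi, L.~Scardia, J.~Verdera, Explicit minimisers for anisotropic Riesz energies, arXiv:2504.11644.

\bibitem{Fur} H.~Furstenberg, Ergodic fractal measures and dimension conservation, \emph{Ergodic Theory Dynam. Systems} \textbf{28} (2008), 405--422.

\bibitem{MMRSV} J.~Mateu, M.G.~Mora, L.~Rondi, L.~Scardia, J.~Verdera, Explicit minimisers for anisotropic Coulomb energies in 3D, \emph{Adv. Math.} \textbf{434} (2023); arXiv:2210.06797.

\bibitem{Mat} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{Mora} M.G.~Mora, Nonlocal anisotropic interactions of Coulomb type, arXiv:2305.14474.

\bibitem{MRS} M.G.~Mora, L.~Rondi, L.~Scardia, The equilibrium measure for a nonlocal dislocation energy, \emph{Comm. Pure Appl. Math.} \textbf{72} (2019), 136--158.

\end{thebibliography}

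\end{document}
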